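\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\newcommand{\zo}{\{0,1\}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\ND}{\mathsf{ND}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\NP}{\mathsf{NP}}
\renewcommand{\P}{\mathsf{P}}
\DeclareMathOperator{\poly}{poly}

\title{Randomized Communication Has No Complete Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

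\begin{document}
\maketitle

\begin{abstract}\noindent
We prove that the communication class $\BPP$, of total functions with polylogarithmic randomized protocols, has no complete problem. In fact, no problem in $\BPP$ is hard even for \emph{constant-cost} communication: for every $Q\in\BPP$ there is a total $n$-bit function that has a constant-cost randomized protocol but requires $n^{\Omega(1)}$ deterministic (or even non-deterministic) queries to $Q$. G\"o\"os, Harms, and Riazanov proved such a bound for the \textsc{Equality} oracle. For general oracles, the previous bound was $\omega(1)$ and applied to oracles of constant cost (Fang, Hambardzumyan, Harms, and Hatami, {\footnotesize STOC 2024}).
\end{abstract}

\section{Introduction}

In this paper we show that no single subroutine accounts for the power of randomness in communication. All functions are \emph{total} unless we say otherwise. Let $\R(F)$ be the public-coin randomized cost of $F$ with error $1/3$. Let $\BPP$ be the class of $n$-bit problems with $\R(F)\le\poly\log n$, and $\BPP_0$ the class of those with $\R(F)=O(1)$.

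Many randomized protocols are deterministic protocols in disguise: they use randomness only to run one fixed subroutine $Q$. Let $\D^Q(F)$ be the least cost of a deterministic protocol for $F$ in which each step either sends a bit or asks an oracle for a value $Q(a(x),b(y))$, where the players compute $a(x)$ and $b(y)$ locally. Here are three candidates for $Q$.

\begin{example}[Equality]
This oracle suffices for the textbook protocols. However, Chattopadhyay, Lovett, and Vinyals \cite{CLV19} showed that \textsc{Integer Inner Product}, which is in $\BPP$, needs linearly many \textsc{Equality} queries. G\"o\"os, Harms, and Riazanov \cite{GHR25} showed that \textsc{RankOne} (does the sum of two matrices over $\bF_2$ have rank at most~1?), which is even in $\BPP_0$, needs $\Theta(\sqrt n)$ queries.
\end{example}

\begin{example}[Hierarchies]
Each such counterexample can itself be used as an oracle. This leads to infinite hierarchies, such as \textsc{Integer Inner Product} in growing dimension \cite{CLV19} and \textsc{$k$-Hamming Distance} \cite{FHHH24}. The second of these does not capture $\BPP_0$ \cite{FGHH25,GHR25}.
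\end{example}

\begin{example}[Gap Hamming Distance]\label{ex:ghd}
Every $n$-bit function of constant cost $c$ is a submatrix of \textsc{Gap Hamming Distance} on $O(n)$ bits, with a gap depending only on $c$ \cite{LS09,FGHH25}. So one query suffices. But this oracle is a \emph{partial} function.
\end{example}

Is there a \emph{total} oracle in $\BPP$ that derandomizes all of $\BPP$? Such an oracle would be a complete problem. Babai, Frankl, and Simon \cite{BFS86} introduced communication complexity classes and found complete problems for every level of the polynomial hierarchy. For $\BPP$, the existence of a complete problem is listed in \cite{FHHH24} among the open problems on randomized communication. We show that there is none, and that constant-cost problems already defeat every candidate.

\begin{theorem}\label{thm:main}
There are absolute constants $C,\delta>0$ such that the following holds for all large $n$. For every $Q\colon\zo^m\times\zo^m\to\zo$ with $m\le 2^{n^\delta}$ and $\R(Q)\le n^\delta$, there is a function $F\colon\zo^n\times\zo^n\to\zo$ with
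\[
\R(F)\le C\qquad\text{and}\qquad \D^Q(F)\ \ge\ \ND^Q(F)\ \ge\ n^\delta .
\]
\end{theorem}

Here $\ND^Q(F)$ is the non-deterministic cost: the least $d_1+d_2$ such that $F$ is an OR of $2^{d_1}$ functions, each with $\D^Q\le d_2$. For a problem $Q=(Q_m)$, the classes $\P^Q$ and $\NP^Q$ allow cost $\poly\log n$ and queries of length $m\le 2^{\poly\log n}$. This covers the reductions of \cite{BFS86}.

\begin{corollary}\label{cor:complete}
$\BPP$ has no complete problem. Moreover, for any countable family $Q^{(1)},Q^{(2)},\ldots\in\BPP$, there is one problem in $\BPP_0$ that lies outside every $\NP^{Q^{(i)}}$.
\end{corollary}

\paragraph*{Lower bounds against particular oracles.}
Earlier polynomial lower bounds use the structure of the oracle, such as its large monochromatic rectangles or its small $\gamma_2$-norm \cite{CLV19,HHH23,GHR25}. Goh and Hatami \cite{GH26} recently improved the bound of \cite{GHR25} to a linear number of \textsc{Equality} queries. Wang and Wu \cite{WW26} proved $\BPP\not\subseteq\P^\NP$ for total functions, which rules out every oracle in $\P^\NP$. Their function has no large monochromatic rectangles, so an argument for all of $\BPP$ cannot rely on the oracle having them. Theorem~\ref{thm:main} uses only that $Q$ is total and has an efficient protocol. In exchange, our exponent $\delta$ is very small and $F$ is not explicit.

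\paragraph*{Lower bounds against general oracles.}
The closest earlier result is due to Fang, Hambardzumyan, Harms, and Hatami \cite{FHHH24}: for every $Q\in\BPP_0$ there is $F\in\BPP_0$ with $\D^Q(F)=\omega(1)$. Their $F$ is \textsc{$k$-Hamming Distance}, which needs only $O(\log n)$ \textsc{Equality} queries, so it says nothing about $\P^Q$. Their theorem allows queries of unbounded length and ours does not; see Remark~\ref{rem:length}.

\subsection*{A Proof in Three Steps}

In Section~\ref{sec:problem} we define a partial function $G$ of constant cost whose undefined entries are extremely rare. A random submatrix of $G$ can then avoid all of them and still contain many interesting entries. Our $F$ is a total submatrix of $G$.

\paragraph*{Analytic step.}
If a total function with an efficient protocol accepts a noticeable fraction of all pairs of strings, then it cannot reject almost all \emph{correlated} pairs (Theorem~\ref{thm:analytic}). This is an average-case form of the pseudodeterministic lower bounds of Gavinsky \cite{Gav25}, G\"o\"os et al.~\cite{GHRSSY26}, and Watson \cite{Wat26}. From them we take the idea of alternating small perturbations with boosting, and from \cite{GLMWZ16} the idea of fixing coordinates to restore density. The two communication bounds among these use gadgets of logarithmic size. We need no gadget, because we track one convex potential.

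\paragraph*{Combinatorial step.}
We connect the typical 1-inputs of $G$ to its typical 0-inputs by a constant number of such correlation moves. It follows that no total function with an efficient protocol approximates $G$ with exponentially small error (Theorem~\ref{thm:average}).

\paragraph*{Information-theoretic step.}
A reduction may encode the inputs in a way that depends on all of $F$. We show that if every total submatrix of $G$ has some encoding, then one encoding works for almost all of $G$ (Theorem~\ref{thm:labels}). This contradicts the previous step. The tool is conditioning to remove correlations, as in \cite{RT12}. Hatami and Hatami \cite{HH22} used random sparse graphs to defeat universal graphs in a similar spirit, but by a counting argument.

\section{The Problem}\label{sec:problem}

Until the end of the proof of Theorem~\ref{thm:main}, $n$ is a large parameter and the input length is $N:=(2n+1)(n^2+1)$. A \emph{configuration} is a triple $(s,t,g)$ with $s,t\in\bF_2^n$ and $g\in\bF_2^{n\times n}$ such that
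\[
g_{ij}=0\quad\text{whenever}\quad s_i\ne t_j .
\]
We call $s_i$ the \emph{spin} of row $i$ and $t_j$ the spin of column $j$. We list the entries of $g$ in a vector and encode the configuration as the outer product
\[
\pi(s,t,g):=(1,s,t)\otimes(1,g)\ \in\ V:=\bF_2^{(2n+1)\times(n^2+1)} .
\]
The first column of this matrix displays $s$ and $t$, and the first row displays $g$, so $\pi$ is injective. Write $|s|$ for the Hamming weight. Define a partial function on $V\times V$ by
\[
G(x,y):=\begin{cases}
1&\text{if $x+y=\pi(s,t,g)$ for a configuration with $|s|\ge 2n/3$,}\\
*&\text{if $x+y=\pi(s,t,g)$ for a configuration with $n/3<|s|<2n/3$,}\\
0&\text{otherwise.}
\end{cases}
\]
The encoding is in the style of the Hadamard PCP \cite{ALMSS98}. Linear proofs shared between the players have also been used to construct total functions with a quantum advantage; see \cite{LG26}.

\begin{proposition}\label{prop:upper}
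$\R(G)=O(1)$.
\end{proposition}
\begin{proof}
The matrix $M=x+y$ encodes a configuration if and only if (i) it has rank at most 1, (ii) its top-left entry is 1, and (iii) for all $i,j$, the two entries meant to hold $s_ig_{ij}$ and $t_jg_{ij}$ are equal.

Condition (i) is \textsc{RankOne}, which has constant cost \cite{SS24,GHR25}: multiply $M$ on both sides by random matrices to obtain a $2\times2$ matrix, which is invertible with probability at least $9/64$ if $M$ has rank at least 2, and never otherwise. Conditions (ii) and (iii) form a system of affine equations, which is checked by one \textsc{Equality} test. If all tests pass, the players estimate $|s|$ by reading $O(1)$ random entries of $s$ from the first column.
\end{proof}

Balanced spins leave less room for $g$, so they are rare.

\begin{lemma}\label{lem:rare}
At most a $2^{0.7n^2-N}$ fraction of the entries of $G$ are undefined.
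\end{lemma}
\begin{proof}
If $n/3<|s|<2n/3$, then each $t_j$ agrees with at most $2n/3$ of the $s_i$. So there are at most $2^{2n}\cdot2^{2n^2/3}\le2^{0.7n^2}$ such configurations.
\end{proof}

We now define the hard distributions. Each row and each column will have one of four \emph{types}:
\begin{center}
\begin{tabular}{c|cccc}
type&1&2&3&4\\\hline
spin&0&0&1&1\\
active?&yes&no&no&yes
\end{tabular}
\end{center}
Given distributions $P,P'$ on types, draw the row types independently from $P$ and the column types independently from $P'$. This determines $\bm s$ and $\bm t$. Let $\bm g_{ij}$ be an independent uniform bit if row $i$ and column $j$ are both active and have the same spin, and let it be 0 otherwise. Write $\mu(P,P')$ for the distribution of $\pi(\bm s,\bm t,\bm g)$. For $b\in\zo$, put $\mu_b:=\mu(P_b,P_b)$, where
\[
P_0:=(0.97,\,0.01,\,0.01,\,0.01),\qquad P_1:=(0.01,\,0.01,\,0.01,\,0.97).
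\]

\begin{lemma}\label{lem:modes}
For $b\in\zo$ there is a distribution $\mu_b'$ within total variation distance $e^{-\Omega(n)}$ of $\mu_b$, such that every $z$ in its support satisfies $\mu'_b(z)\le2^{-0.9n^2}$ and $G(x,x+z)=b$ for all $x$.
\end{lemma}
\begin{proof}
Condition on at least $0.95n$ rows and $0.95n$ columns having the most likely type. This event has probability $1-e^{-\Omega(n)}$ by the Chernoff bound. It forces $|\bm s|\le0.05n$ if $b=0$, and $|\bm s|\ge0.95n$ if $b=1$. For any such choice of types, $\bm g$ contains at least $0.9n^2$ independent uniform bits.
\end{proof}

\section{Analytic Step}

For $\rho\in[-\frac12,\frac12]^n$, let $\nu_\rho$ be the distribution on $\{\pm1\}^n\times\{\pm1\}^n$ in which the pairs $(\bm x_i,\bm y_i)$ are independent and
\[
\Pr[\bm x_i=a,\ \bm y_i=b]=(1+\rho_iab)/4 .
\]
Thus $\nu_0$ is uniform. Write $\nu_\rho(T)$ for the probability that $T(\bm x,\bm y)=1$. When all $\rho_i=1/2$, a constant-cost protocol distinguishes $\nu_\rho$ from $\nu_0$. The next theorem limits how sharply an efficient \emph{total} function can do so.

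\begin{theorem}\label{thm:analytic}
There is an absolute constant $K\ge1$ with the following property. Let $n\ge3$, $c\ge1$, and $0<\gamma\le1$. If $T\colon\{\pm1\}^n\times\{\pm1\}^n\to\zo$ has $\R(T)\le c$, then for all $\rho\in[-\frac12,\frac12]^n$,
\begin{equation}\label{eq:analytic}
\nu_\rho(T)\ \ge\ \nu_0(T)^{Kc/\gamma}\cdot\exp\Big(-Kc\ln n\cdot\Big(\frac{c\ln n}{\gamma}+\gamma n\Big)\Big).
\end{equation}
\end{theorem}

\begin{proof}
Amplify the protocol and fix its randomness. After multiplying $c$ by an absolute constant, we obtain the following property. It is the only way in which we use totality.
\begin{itemize}
\item[$(\star)$] For every $0<\epsilon\le1/2$, every rectangle $R$ can be partitioned into at most $\epsilon^{-c}$ rectangles, labelled 0 or 1, so that the labels disagree with $T$ on at most an $\epsilon$ fraction of $R$.
\end{itemize}
For a set $S$ of coordinates and $a,b\in\{\pm1\}^S$, let $T_{a,b}$ be the function on the remaining coordinates obtained by fixing $x_S=a$ and $y_S=b$. It inherits $(\star)$. Set
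\[
q:=10c,\qquad \beta:=3/\gamma,\qquad L:=20(c\ln n+\gamma^2n),\qquad \Gamma_k:=2L+3qL\sum_{j=1}^k\frac1j .
\]

\paragraph{The potential.}
For $0\le u\le v$, let $\phi(u,v):=u^q/v^{q-1}$, with $\phi(0,0):=0$. This function is convex and homogeneous of degree one, and hence subadditive. For a rectangle $R$, let $v$ be its uniform measure, let $u$ be the uniform measure of $R\cap T^{-1}(1)$, and let $p=u/v$. The \emph{score} of $R$ is $\phi(u,v)=vp^q$. Let $\Psi(T)\in[0,1]$ be the largest score of a rectangle.

We prove by induction on $k\le n$ that every $T$ on $k$ coordinates with property $(\star)$ satisfies
\begin{equation}\label{eq:induction}
\nu_\rho(T)\ \ge\ \big(\Psi(T)\,e^{-\Gamma_k}\big)^\beta\qquad\text{for all }\rho\in[-\tfrac12,\tfrac12]^k .
\end{equation}
This implies \eqref{eq:analytic}, because the whole matrix has score $\nu_0(T)^q$ and $\beta\Gamma_n=O(cL\ln n/\gamma)$.

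Write $\Psi=\Psi(T)$. We may assume $\Psi>0$. Each value of a pair $(\bm x_i,\bm y_i)$ has probability at least $1/8\ge e^{-3}$. So if $k<2L$, then $\nu_\rho(T)\ge e^{-6L}\ge e^{-\beta\Gamma_k}$ and we are done. From now on $k\ge2L$.

Suppose that $\Psi(T_{a,b})\ge e^{\gamma|S|}\Psi$ for some nonempty $S$ and some $a,b$. Then induction gives
\[
\nu_\rho(T)\ \ge\ e^{-3|S|}\big(e^{\gamma|S|}\,\Psi\,e^{-\Gamma_k}\big)^\beta=\big(\Psi e^{-\Gamma_k}\big)^\beta .
\]
We may therefore assume that
\begin{equation}\label{eq:nogain}
\Psi(T_{a,b})\le e^{\gamma|S|}\,\Psi\qquad\text{for all $S$ and all $a,b\in\{\pm1\}^S$.}
\end{equation}
Fix a rectangle $R=A\times B$ of score $\Psi$, with parameters $u,v,p$.

\begin{claim}\label{cl:pure}
$p\ge1/2$.
\end{claim}
\begin{proof}[Proof of claim]
Suppose $p<1/2$, and apply $(\star)$ to $R$ with $\epsilon=p^4\le p/8$. The parts labelled 1 have total measure at most $\frac98pv$, and their 1-entries have total measure at least $\frac78pv$. By subadditivity, their scores sum to at least
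\[
\tfrac78\,pv\,(\tfrac79)^{q-1}\ \ge\ pv\,(\tfrac79)^q\ >\ v\,p^{1+q/2}.
\]
There are at most $p^{-4c}$ parts, so one has score greater than $vp^{1+q/2+4c}\ge vp^q=\Psi$. This is a contradiction.
\end{proof}

\begin{claim}\label{cl:spread}
For all $S$ and $a\in\{\pm1\}^S$, we have $\Pr_{\bm x\sim A}[\bm x_S=a]\le4e^{\gamma|S|}2^{-|S|}$. The same holds for $B$.
\end{claim}
\begin{proof}[Proof of claim]
Let $A'=\{x\in A: x_S=a\}$, which we may assume is nonempty. Let $R'=A'\times B$, with parameters $u',v'$. Since $R\smallsetminus R'$ is a rectangle and the convex function $\phi$ lies above its tangent plane at $(u,v)$,
\[
\phi(u,v)\ \ge\ \phi(u-u',v-v')\ \ge\ \phi(u,v)-qp^{q-1}u'+(q-1)p^qv' .
\]
Hence $u'/v'\ge(1-1/q)p$. As $(1-1/q)^q\ge1/4$, the score of $R'$ is at least $v'p^q/4=\Psi|A'|/(4|A|)$.

Now split $R'$ into $2^{|S|}$ parts according to the value $b$ of $y_S$. The score of a part is $4^{-|S|}$ times its score as a rectangle of $T_{a,b}$. By subadditivity and \eqref{eq:nogain}, the score of $R'$ is at most $2^{-|S|}e^{\gamma|S|}\Psi$. Comparing the two bounds proves the claim.
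\end{proof}

Define $h(x,y):=\sum_i\rho_ix_iy_i$. Below, $\E_{R'}$ denotes the uniform average over $R'$.

\begin{claim}\label{cl:means}
If $R'=A'\times B'\subseteq R$ and $\theta=|R'|/|R|>0$, then $|\E_{R'}[h]|\le2\ln(16/\theta)+8\gamma^2k$.
\end{claim}
\begin{proof}[Proof of claim]
Let $m=\E_{\bm x\sim A'}[\bm x]$ and $w=m/2$. Let $\bm S$ contain each $i$ independently with probability $|w_i|$. Then
\[
\prod_i(1+w_ix_i)=\E_{\bm S}\Big[2^{|\bm S|}\cdot\mathbf 1\big[x_i=\operatorname{sign}(w_i)\text{ for all }i\in\bm S\big]\Big].
\]
By Claim~\ref{cl:spread} and $e^\gamma-1\le2\gamma$,
\[
\E_{\bm x\sim A}\prod_i(1+w_i\bm x_i)\ \le\ 4\,\E\big[e^{\gamma|\bm S|}\big]\ \le\ 4e^{2\gamma\|w\|_1}\ \le\ 4e^{\gamma\sqrt k\,\|m\|_2}.
\]
For a lower bound, keep only the terms with $\bm x\in A'$. Using $\ln(1+\tau)\ge\tau-\tau^2$ for $|\tau|\le1/2$ and Jensen's inequality, the left side is at least
\[
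\frac{|A'|}{|A|}\,e^{\langle w,m\rangle-\|w\|_2^2}=\frac{|A'|}{|A|}\,e^{\|m\|_2^2/4}.
\]
Since $\gamma\sqrt k\,\|m\|_2\le\|m\|_2^2/8+2\gamma^2k$, we get $\|m\|_2^2\le8\ln(4|A|/|A'|)+16\gamma^2k$. The mean $m'$ of $B'$ satisfies the analogous bound. Finally,
$|\E_{R'}[h]|=|\sum_i\rho_im_im'_i|\le(\|m\|_2^2+\|m'\|_2^2)/4$.
\end{proof}

Taking $R'=R$ gives $|\E_R[h]|\le L$. Next apply $(\star)$ to $R$ with $\epsilon=1/k$. The relative sizes $\theta_\ell$ of the parts satisfy $\sum_\ell\theta_\ell\ln(1/\theta_\ell)\le c\ln k$. Since $|h|\le k/2$,
\[
|\E_R[hT]|\ \le\ \tfrac12+\sum_\ell\theta_\ell\big(2\ln(16/\theta_\ell)+8\gamma^2k\big)\ \le\ 7+2c\ln k+8\gamma^2k\ \le\ L/2 .
\]
By Claim~\ref{cl:pure}, we conclude that $|\E_R[h\mid T=1]|\le L$.

\paragraph{Correlating one coordinate.}
Choose $\bm i\in[k]$ uniformly, and choose $(\bm a,\bm b)$ as the $\bm i$-th pair under $\nu_\rho$. Fixing coordinate $\bm i$ to $(\bm a,\bm b)$ turns $R$ into a rectangle of $T_{\bm a,\bm b}$, with some parameters $\bm u,\bm v$. The $i$-th pair has density $1+\rho_ix_iy_i$ with respect to the uniform distribution, so
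\[
\E[\bm u]=u\Big(1+\frac{\E_R[h\mid T=1]}k\Big)\ge u\Big(1-\frac Lk\Big),\qquad
\E[\bm v]=v\Big(1+\frac{\E_R[h]}k\Big)\le v\Big(1+\frac Lk\Big).
\]
By convexity of $\phi$ and $L/k\le1/2$,
\[
\E\big[\Psi(T_{\bm a,\bm b})\big]\ \ge\ \phi(\E[\bm u],\E[\bm v])\ \ge\ \Psi\,e^{-3qL/k}.
\]
Now $\nu_\rho(T)$ is the average acceptance probability of $T_{\bm a,\bm b}$ when the remaining coordinates are drawn from $\nu_\rho$. By induction and Jensen's inequality,
\[
\nu_\rho(T)\ \ge\ \E\Big[\big(\Psi(T_{\bm a,\bm b})\,e^{-\Gamma_{k-1}}\big)^\beta\Big]\ \ge\ \big(\Psi\,e^{-3qL/k-\Gamma_{k-1}}\big)^\beta=\big(\Psi e^{-\Gamma_k}\big)^\beta .
\]
This proves \eqref{eq:induction}.
\end{proof}

\section{Combinatorial Step}

For $T\colon V\times V\to\zo$ and a distribution $\mu$ on $V$, write
\[
T[\mu]:=\Pr[T(\bm x,\bm x+\bm z)=1],\qquad\text{where $\bm x\in V$ is uniform and $\bm z\sim\mu$ is independent of it.}
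\]

\begin{theorem}\label{thm:average}
There is a constant $\alpha\in(0,1)$ such that, for all large $n$, every $T\colon V\times V\to\zo$ with $\R(T)\le n^\alpha$ and $T[\mu_1]\ge\exp(-\sqrt n)$ satisfies $T[\mu_0]\ge\exp(-n^{1-\alpha})$.
\end{theorem}

We will walk from $\mu_1$ to $\mu_0$ by moves of the following kind.

\begin{definition}[Move]
Write $\mu\to\mu'$ if the two distributions on $V$ can be sampled as follows. First draw side information $\bm\xi$, with the same law in both cases. It determines a point $z_0\in V$ and, for each $i\in[n]$, a finite set $\Omega_i$, a map $f_i\colon\Omega_i\to V$, and distributions $\lambda_i,\lambda_i'$ on $\Omega_i$ with
\[
|\lambda'_i(\omega)-\lambda_i(\omega)|\le\lambda_i(\omega)/4\qquad\text{for all }\omega\in\Omega_i .
\]
Then output $z_0+\sum_if_i(\bm\omega_i)$, where the $\bm\omega_i$ are drawn independently from $\lambda_i$ (for $\mu$) or from $\lambda_i'$ (for $\mu'$).
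\end{definition}

\begin{lemma}\label{lem:move}
If $\mu\to\mu'$ and $T\colon V\times V\to\zo$ has $\R(T)\le c$, where $c\ge1$, then \eqref{eq:analytic} holds with $T[\mu]$ in place of $\nu_0(T)$ and $T[\mu']$ in place of $\nu_\rho(T)$.
\end{lemma}
\begin{proof}
Draw $\bm\xi$, a uniform $\bm w\in V$, and two independent samples $\bm\omega_i,\bm\omega_i'\sim\lambda_i$ for each $i$. The function $\kappa_i:=\lambda_i'/\lambda_i-1$ has mean zero under $\lambda_i$, and $|\kappa_i|\le1/4$. Put
\[
\bm\rho_i:=\kappa_i(\bm\omega_i)-\kappa_i(\bm\omega_i')\in[-\tfrac12,\tfrac12],\qquad \bm d_i:=f_i(\bm\omega_i)+f_i(\bm\omega_i'),
\]
and define, for $x,y\in\{\pm1\}^n$,
\[
\bm T'(x,y):=T\Big(\bm w+\sum_{i:\,x_i=-1}\bm d_i,\ \ \bm w+z_0+\sum_if_i(\bm\omega_i)+\sum_{i:\,y_i=-1}\bm d_i\Big).
\]
Every outcome of $\bm T'$ is total and has cost at most $c$. The two arguments of $T$ sum to $z_0+\sum_if_i(\bm\omega_i^*)$, where $\bm\omega_i^*=\bm\omega_i$ if $x_i=y_i$ and $\bm\omega_i^*=\bm\omega_i'$ otherwise. Because of $\bm w$, the first argument is uniform and independent of this sum.

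Condition on $\bm\xi$. If $(x,y)$ is drawn from $\nu_0$, the $\bm\omega_i^*$ are independent with laws $\lambda_i$. If it is drawn from $\nu_{\bm\rho}$, they are independent and
\[
\Pr[\bm\omega_i^*=\omega]=\lambda_i(\omega)\,\E\Big[\frac{1+\kappa_i(\omega)-\kappa_i(\bm\omega_i')}2\Big]+\lambda_i(\omega)\,\E\Big[\frac{1-\kappa_i(\bm\omega_i)+\kappa_i(\omega)}2\Big]=\lambda_i'(\omega).
\]
So $\E[\nu_0(\bm T')]=T[\mu]$ and $\E[\nu_{\bm\rho}(\bm T')]=T[\mu']$. Apply Theorem~\ref{thm:analytic} to each outcome and average. Jensen's inequality applies because $Kc/\gamma\ge1$.
\end{proof}

\begin{lemma}\label{lem:chain}
There is a sequence of $r=2304$ moves leading from $\mu_1$ to $\mu_0$.
\end{lemma}
\begin{proof}
Suppose all entries of $P$ are at least $0.01$, and $\tilde P$ is obtained by shifting mass $1/400$ from type $\ell+1$ to type $\ell$. Then $|\tilde P-P|\le P/4$ pointwise. We claim that $\mu(P,P')\to\mu(\tilde P,P')$ for every $P'$.

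\paragraph{Changing activity ($\ell=1$ or $\ell=3$).}
Let $\bm\xi$ consist of $\bm s$ and all column types. Its law does not change, because types $\ell$ and $\ell+1$ have the same spin. Let $\bm\omega_i$ consist of the type of row $i$ and the $i$-th row of $\bm g$. Given $\bm\xi$, these are independent. Replacing $P$ by $\tilde P$ multiplies the probability of each outcome of $\bm\omega_i$ by the value of $\tilde P/P$ at its type. Writing $g^{(i)}$ for $g$ with all rows except the $i$-th set to zero, we have the required form
\[
\pi(s,t,g)=(1,s,t)\otimes(1,0)+\sum_i(1,s,t)\otimes(0,g^{(i)}).
\]

\paragraph{Changing spins ($\ell=2$).}
Let $\bm\xi$ consist of all column types, the set of rows of type 1, the set of rows of type 4, and $\bm g$. Its law does not change, because types 2 and 3 are both inactive. Let $\bm\omega_i$ be the type of row $i$. Given $\bm\xi$, these are independent, and their probabilities again change by the factor $\tilde P/P$. Writing $e_i$ for the $i$-th unit vector, we have
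\[
\pi(s,t,g)=(1,0,t)\otimes(1,g)+\sum_is_i\,(0,e_i,0)\otimes(1,g).
\]

This proves the claim, and the same argument applies to columns. Starting from $P_1$, shift mass $0.96$ from type 4 to type 3, then to type 2, and then to type 1. This takes $3\cdot384$ moves, keeps all entries at least $0.01$, and ends at $P_0$. Do this first for the rows and then for the columns.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Let $\tau_j:=3^{-j}/2$ and $\alpha:=\tau_r/10$. Suppose $\mu\to\mu'$ and $T[\mu]\ge\exp(-n^{1-\tau})$, where $\tau=\tau_j$ for some $j<r$. Apply Lemma~\ref{lem:move} with $c=n^\alpha\le n^{\tau/10}$ and $\gamma=n^{-\tau/2}$. For large $n$,
\[
\ln\frac1{T[\mu']}\ \le\ K\big(n^{1-0.4\tau}+n^{0.7\tau}\ln^2n+n^{1-0.4\tau}\ln n\big)\ \le\ n^{1-\tau/3}.
\]
We start from $T[\mu_1]\ge\exp(-n^{1-\tau_0})$. After the $r$ moves of Lemma~\ref{lem:chain}, we reach $T[\mu_0]\ge\exp(-n^{1-\tau_r})\ge\exp(-n^{1-\alpha})$.
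\end{proof}

\section{Information-Theoretic Step}

Say that $F$ \emph{embeds} in $U$ if there are maps $a,b$ with $F(x,y)=U(a(x),b(y))$ for all $x,y$. We call $a(x)$ and $b(y)$ \emph{labels}. The next theorem holds for any partial function.

\begin{theorem}\label{thm:labels}
Let $G$ be a partial function on $V\times V$, where $|V|=2^N$, with at most an $\epsilon>0$ fraction of undefined entries. Suppose every total submatrix of $G$ embeds in $U\colon\zo^m\times\zo^m\to\zo$. Let $\zeta$ be a distribution on $V\times V$ that has uniform marginals and is pointwise at most $\Delta$ times the uniform distribution. Then there are maps $a,b\colon V\to\zo^m$ with
\[
\Pr_{(\bm x,\bm y)\sim\zeta}\big[U(a(\bm x),b(\bm y))\ne G(\bm x,\bm y)\big]\ \le\ 16\,(\epsilon\Delta k^2)^{1/4},\qquad\text{where } k:=N+m+1 .
\]
\end{theorem}

\begin{proof}
Let $\eta:=(\epsilon\Delta k^2)^{1/4}$. We may assume $\eta\le1/2$. Put $L:=\lceil\Delta k/\eta\rceil$ and $M:=\lceil Lk/\eta^2\rceil$. Then $2L\le M\le4\Delta k^2/\eta^3$, and so $M\epsilon\le4\eta$. Information is measured in bits.

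\paragraph{A random labelled submatrix.}
Fix an embedding in $U$ for each total submatrix of $G$. Draw $\bm x_1,\dots,\bm x_M,\bm y_1,\dots,\bm y_M\in V$ independently and uniformly. Let $\bm Y$ be the set of all $\bm y_j$, and let $\bm X$ be the set of those $\bm x_i$ for which $G(\bm x_i,y)$ is defined for all $y\in\bm Y$. The submatrix $\bm X\times\bm Y$ is total, so its embedding provides labels $\bm a_i$ and $\bm b_j$. Put $\bm a_i=\bot$ when $\bm x_i\notin\bm X$. This happens with probability at most $M\epsilon\le4\eta$.

Write $\hat{\bm x}_i=(\bm x_i,\bm a_i)$ and $\hat{\bm y}_j=(\bm y_j,\bm b_j)$. Each has entropy at most $k$. The embedding depends only on the sets $\bm X$ and $\bm Y$, so the joint law is invariant under permuting the indices $i$, and under permuting the indices $j$. Call a pair $((x,a),(y,b))$ \emph{wrong} if $a\ne\bot$ and $U(a,b)\ne G(x,y)$. The pair $(\hat{\bm x}_i,\hat{\bm y}_j)$ is never wrong.

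\paragraph{Removing correlations.}
By the chain rule,
\[
\sum_{\ell=0}^{L-1}\I(\hat{\bm x}_{\ell+1};\hat{\bm y}_1\mid\hat{\bm x}_1,\dots,\hat{\bm x}_\ell)\le k .
\]
So we can fix $\ell<L$ such that $\bm W:=(\hat{\bm x}_1,\dots,\hat{\bm x}_\ell)$ satisfies $\I(\hat{\bm x}_{\ell+1};\hat{\bm y}_1\mid\bm W)\le k/L\le\eta/\Delta$.

Let $A_w$ and $B_w$ be the laws of $\hat{\bm x}_{\ell+1}$ and $\hat{\bm y}_1$ given $\bm W=w$. Let $e_w$ be the probability of a wrong pair under $A_w\times B_w$. The true joint law given $\bm W=w$ avoids wrong pairs, so its KL divergence from $A_w\times B_w$ is at least $\log\frac1{1-e_w}\ge e_w$. Therefore
\begin{equation}\label{eq:wrong}
\E[e_{\bm W}]\le\eta/\Delta .
\end{equation}

\paragraph{The inputs stay nearly uniform.}
The variables $\bm x_{\ell+1},\dots,\bm x_M$ are independent, so $\sum_{i>\ell}\I(\bm x_i;\bm W)$ is at most the entropy of $\bm W$, which is at most $Lk$. By symmetry,
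\[
\I(\bm x_{\ell+1};\bm W)\le \frac{Lk}{M-\ell}\le2\eta^2 .
\]
In the same way, $\I(\bm y_1;\bm W)\le\eta^2$. By Pinsker's inequality, the law of $\bm x_{\ell+1}$ given $\bm W$ is at expected total variation distance at most $\eta$ from uniform, and so is the law of $\bm y_1$ given $\bm W$.

Call $x$ \emph{bad} for $w$ if $A_w$ gives probability less than $2^{-N}/2$ to the event that the input is $x$ and the label is not $\bot$. Call $y$ bad for $w$ if $B_w$ gives probability less than $2^{-N}/2$ to the input being $y$. Suppose a fraction $\theta$ of the $x$'s is bad. Under $A_w$, the probability of a bad input with a label other than $\bot$ is at most $\theta/2$. It is also at least $\theta$, minus the distance from uniform, minus the probability of $\bot$. So the expected fraction of bad $x$'s is at most $2(\eta+4\eta)=10\eta$. Similarly, the expected fraction of bad $y$'s is at most $2\eta$.

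\paragraph{One labelling for all of $G$.}
Draw $w$ from the law of $\bm W$. For each $x$ that is not bad, draw $a(x)$ from $A_w$ conditioned on the input being $x$ and the label not being $\bot$. For each $y$ that is not bad, draw $b(y)$ from $B_w$ conditioned on the input being $y$. Make these choices independently, and label bad inputs arbitrarily.

Given $w$, consider the pairs $(x,y)$ in which neither input is bad and $U(a(x),b(y))\ne G(x,y)$. Their expected uniform measure is at most $4e_w$, so their expected $\zeta$-measure is at most $4\Delta e_w$. Since $\zeta$ has uniform marginals, \eqref{eq:wrong} shows that the expected total error is at most $4\eta+10\eta+2\eta=16\eta$. Some outcome achieves this bound.
\end{proof}

We can now combine the three steps.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha$ be as in Theorem~\ref{thm:average}, and let $d:=\lfloor n^{\alpha/3}\rfloor$. Let $Q$ be a function on $m\le2^{\sqrt n}$ bits with $\R(Q)\le n^{\alpha/3}$. We show that some total submatrix $F$ of $G$ has $\ND^Q(F)>d$. Suppose there is none.

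We first package all oracle protocols of depth $d$ into one function $Q^*$. Consider the complete binary tree of depth $d$. Each player's input to $Q^*$ lists an $m$-bit string for every inner node. Alice's input also lists an output bit for every leaf, and one of three kinds for every inner node: Alice speaks, Bob speaks, or query. To evaluate $Q^*$, walk down from the root. At each node, follow the first bit of the speaker's string, or at a query node, the value of $Q$ on the two strings. Output the bit at the leaf that is reached.

The function $Q^*$ is total, its inputs have at most $2^d(m+3)$ bits, and every $F$ with $\D^Q(F)\le d$ embeds in it. Simulating each query with error $1/(3d)$ gives
\[
\R(Q^*)=O(d\log d\cdot n^{\alpha/3})\le n^\alpha .
\]
Let $U$ be the OR of $2^d$ copies of $Q^*$ on disjoint inputs. Its inputs have $2^{O(\sqrt n)}$ bits. By our assumption, every total submatrix of $G$ embeds in $U$.

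Let $\zeta$ be the law of $(\bm x,\bm x+\bm z)$, where $\bm x$ is uniform and $\bm z\sim(\mu_0'+\mu_1')/2$. By Lemmas~\ref{lem:rare} and~\ref{lem:modes}, Theorem~\ref{thm:labels} applies with
\[
\epsilon=2^{0.7n^2-N},\qquad\Delta=2^{N-0.9n^2},\qquad k=2^{O(\sqrt n)}.
\]
It gives a total function $T(x,y)=U(a(x),b(y))$ that agrees with $G$ except with probability $2^{-\Omega(n^2)}$ under $\zeta$. By Lemma~\ref{lem:modes},
\[
T[\mu_1]\ge1/2\qquad\text{and}\qquad T[\mu_0]\le e^{-\Omega(n)} .
\]
Now $T$ is an OR of $2^d$ total functions that embed in $Q^*$. One of them, say $T_1$, has $T_1[\mu_1]\ge2^{-d-1}\ge\exp(-\sqrt n)$. It also has $\R(T_1)\le n^\alpha$ and $T_1[\mu_0]\le T[\mu_0]\le e^{-\Omega(n)}$. This contradicts Theorem~\ref{thm:average}.

So the desired $F$ exists, and $\R(F)\le\R(G)=O(1)$ by Proposition~\ref{prop:upper}. Finally, we rename the input length. For a given length $n'$, take the largest $n$ with $N\le n'$, so that $n'=\Theta(n^3)$. Duplicate rows and columns to make $F$ an $n'$-bit function. The theorem follows with $\delta=\alpha/10$.
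\end{proof}

\section{Consequences}

\subsection{Complete Problems and Hierarchies}

Many oracles can be merged into one.

\begin{lemma}\label{lem:merge}
Let $\mathcal Q$ be a collection of at most $2^m$ functions, each on at most $m$ bits and each of cost at most $c$. Then all of them embed in one function on $2m$ bits of cost $O(c+1)$.
\end{lemma}
\begin{proof}
Each player receives the index of a member of $\mathcal Q$ and an input to it. The value is 0 if the indices differ, and is the value of the indexed function otherwise. The players test the indices with the \textsc{Equality} protocol. If the test passes, they run an amplified protocol for the indexed function.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complete}]
For each large $n$, let $\mathcal Q_n$ consist of all $Q^{(i)}_m$ with $i\le n$, $m\le2^{n^{\delta/2}}$, and $\R(Q^{(i)}_m)\le n^{\delta/2}$. Merge them by Lemma~\ref{lem:merge}, and let $F_n$ be the function that Theorem~\ref{thm:main} provides for the merged oracle. Then $(F_n)\in\BPP_0$.

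Fix $i$. Since $\R(Q^{(i)}_m)\le\poly\log m$, there is $\delta_i>0$ such that, for large $n$, the collection $\mathcal Q_n$ contains $Q_m^{(i)}$ for all $m\le2^{n^{\delta_i}}$. So every non-deterministic protocol for $F_n$ that makes queries of this length to $Q^{(i)}$ has cost at least $n^\delta$.
\end{proof}

\subsection{Explicit Oracles}

One could still hope to generate $\BPP_0$ from all the problems that have a reasonable description. This is also impossible.

\begin{corollary}
There is a problem in $\BPP_0$ that lies outside $\NP^Q$ for every $Q\in\BPP$ that is computable by a Turing machine or by circuits of quasi-polynomial size.
\end{corollary}
\begin{proof}
There are countably many computable problems, so the previous proof handles them. In that proof, also add to $\mathcal Q_n$ every function that has at most $2^{n^{\delta/2}}$ input bits, cost at most $n^{\delta/2}$, and a circuit of size at most $2^{n^{\delta/2}}$. Such a function has a description of $2^{O(n^{\delta/2})}$ bits, so the merged oracle still satisfies the hypotheses of Theorem~\ref{thm:main}. If $Q\in\BPP$ has circuits of quasi-polynomial size, then for large $n$ this adds every $Q_m$ with $m\le2^{\poly\log n}$.
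\end{proof}

\subsection{Universal Matrices}

Constant-cost communication is closely tied to small universal graphs \cite{HWZ22}. By Example~\ref{ex:ghd}, all $n$-bit functions of cost at most $C$ embed in a single function on $O(n)$ bits. An embedding is a one-query protocol, so Theorem~\ref{thm:main} shows that such a universal function is much harder than the functions it contains.

\begin{corollary}
For large $n$, if every $n$-bit function of cost at most $C$ embeds in a function $U$ on at most $2^{n^\delta}$ bits, then $\R(U)>n^\delta$.
\end{corollary}

\begin{remark}[Query length]\label{rem:length}
Some bound on $m$ is necessary in Theorem~\ref{thm:main}. By Lemma~\ref{lem:merge}, all $n$-bit functions of cost at most $C$ embed in one constant-cost function on $O(4^n)$ bits. So the bounds on query length, oracle cost, and number of queries are each optimal up to the value of $\delta$.

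For constant-cost oracles, \cite{FHHH24,GHR25} allow queries of unbounded length. In that model the cost of $F$ must be allowed to depend on the oracle. We leave open whether the $\omega(1)$ bound of \cite{FHHH24} can be improved to $n^{\Omega(1)}$ there.
\end{remark}

\end{document}
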